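# Negative association does not imply Lipschitz concentration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mossel's conjecture, recorded by Pemantle and Peres, asserts that Lipschitz functions of $n$ negatively associated bits have Gaussian concentration on the scale $\sqrt n$. We disprove it: the variance can be as large as $n^{4/3-o(1)}$. We also prove that the conjectured inequality does hold for polynomials of bounded degree, and that it holds for all Lipschitz functions once each bit is resampled with probability $1/2$.

## 1. Introduction

A random vector $X\in\{-1,1\}^n$ is *negatively associated* (NA) if
$$\operatorname{Cov}(f(X_A),g(X_B))\le 0$$
for all disjoint $A,B\subset[n]$ and all coordinatewise nondecreasing $f,g$ [8]. A function on the cube is *1-Lipschitz* if flipping one coordinate changes it by at most 1. The following question was asked by Mossel in 2009 and is Conjecture 1.2 in Pemantle and Peres [11].

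**Conjecture.** There are constants $c_0,c>0$ such that every NA vector $X\in\{-1,1\}^n$ and every 1-Lipschitz $f$ satisfy
$$\mathbb P\big(f(X)-\mathbb Ef(X)\ge t\big)\le c_0\exp(-ct^2/n),\qquad t>0 .$$

### Previous results

For independent bits this is McDiarmid's inequality [9]. Pemantle and Peres [11] proved it for strongly Rayleigh measures and for homogeneous measures with the stochastic covering property. Adamczak and Polaczyk [2] proved weighted versions under stochastic covering. Garbe and Vondrák [6] proved it under negative regression, and named the NA case as their main open question. Eldan and Shamir [5] obtained a variance bound $O(n^{2-c})$ for Rayleigh measures. All these hypotheses involve conditioned or tilted measures, which NA does not control.

Under NA alone, Chernoff bounds are known for sums [3, 10]. Duppala, Li, Luque, Srinivasan and Valieva [4] proved a lower-tail bound for monotone submodular functions, relative to their mean under the product measure.

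In the negative direction, the only obstruction we know of is the example of antithetic pairs in [11]. It forces $c\le1$, and it was suggested there as possibly the worst case.

### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that the following hold for all sufficiently large $n$.

(a) There are an NA vector $X\in\{-1,1\}^n$ with $\mathbb EX=0$ and a 1-Lipschitz function $f$ such that
$$\operatorname{Var}f(X)\ge c\,\frac{n^{4/3}}{\log^8n}.$$

(b) For every $t\in[n^{2/3},\,n/\log^7n]$ there are an NA vector $X\in\{-1,1\}^n$ with $\mathbb EX=0$ and a 1-Lipschitz function $f$ such that
$$\mathbb P\big(f(X)-\mathbb Ef(X)\ge t\big)\ge\exp\Big(-C\,\frac{t^3\log^{12}n}{n^2}\Big).$$

The conjecture would give $\operatorname{Var}f(X)=O(n)$, so it is false. By (b), it fails at every scale $n^{2/3}\le t=o(n/\log^{12}n)$.

Two natural weakenings of the conjecture are true.

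**Theorem 2.** Let $X\in\{-1,1\}^n$ be NA, let $f$ be 1-Lipschitz, and let $t>0$.

(a) If $f$ is a polynomial of degree at most $d$, then
$$\mathbb P\big(f(X)-\mathbb Ef(X)\ge t\big)\le\exp\big(-t^2/(16^dn)\big).$$

(b) Let $\widetilde X$ be obtained by replacing each coordinate of $X$, independently with probability $1/2$, by an independent fair sign. Then, with no restriction on the degree,
$$\mathbb P\big(f(\widetilde X)-\mathbb Ef(\widetilde X)\ge t\big)\le\exp\big(-2t^2/(3n)\big).$$

We do not determine whether the exponent $4/3$ in Theorem 1 is optimal.

### Method

Our argument bears some resemblance to the work of Adamczak, Kotowski, Polaczyk and Strzelecki on the Ising model [1]. They regard an arbitrary function of dependent spins as a tetrahedral polynomial, so that discrete gradients become classical derivatives. They then absorb the derivative terms into an auxiliary Gaussian vector.

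In [1] this yields moment estimates. Here we prove a correlation inequality. We bound the dependence across each cut by mixed second derivatives, and cancel those terms with an auxiliary negatively correlated Gaussian vector. The result is a general way of constructing NA measures (Proposition 4).

We apply it to a measure with a hidden real parameter, encoded by parities on an expanding hypergraph. The whole configuration responds strongly to the parameter. In every partition of the coordinates, however, one side responds only weakly.

### Conventions

We identify a function $\Phi$ on $\{-1,1\}^V$ with its tetrahedral extension, the unique polynomial extension that is affine in each variable. If $\xi$ has independent $\pm1$ coordinates with mean vector $m\in[-1,1]^V$, then
$$\mathbb E\Phi(\xi)=\Phi(m).\tag{1}$$
Hence bounds on $\Phi$ and its partial derivatives extend from the vertices to $[-1,1]^V$. For a measure $P$ on the discrete cube, $P\Phi$ denotes the integral of $\Phi$, and $P_A$ denotes the marginal on $A$.

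We use two standard facts.

* **Gaussian interpolation.** Let $G^\tau$ be a centered Gaussian vector whose covariance $\Sigma^\tau$ is affine in $\tau$. If $\Psi$ is smooth with derivatives of polynomial growth, then
$$\frac d{d\tau}\mathbb E\Psi(G^\tau)=\frac12\sum_{i,j}\dot\Sigma_{ij}\,\mathbb E\,\partial_i\partial_j\Psi(G^\tau).$$
* **Bounded differences** [9]. Let $\Psi$ be a function of independent variables that changes by at most $c_i$ when the $i$th variable is changed. Then, for all real $\zeta$,
$$\mathbb E\exp\big(\zeta(\Psi-\mathbb E\Psi)\big)\le\exp\Big(\frac{\zeta^2}8\sum_i c_i^2\Big).$$

## 2. A Gaussian criterion for negative association

**Lemma 3.** Let $J$ be a symmetric $V\times V$ matrix with zero diagonal and $\sum_j|J_{ij}|\le1/4$ for all $i$. Let $G\sim N(0,\mathrm{Id}-J)$. There is a random vector $Z\in\{-1,1\}^V$ such that $\mathbb E\Phi(Z)=\mathbb E\Phi(G)$ for every tetrahedral $\Phi$.

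*Proof.* The matrix $\mathrm{Id}-J$ is diagonally dominant, so $G$ exists. Every tetrahedral $\Phi$ satisfies
$$\Phi(G)=\sum_{z\in\{-1,1\}^V}\Phi(z)\,2^{-|V|}\prod_{i\in V}(1+z_iG_i).$$
It therefore suffices to show, for each fixed $z$, that $p(S)=\mathbb E\prod_{i\in S}(1+z_iG_i)$ is positive for all $S\subset V$. For $i\in S$, Gaussian integration by parts gives the monomer–dimer recursion of [7]:
$$p(S)=p(S\setminus\{i\})-\sum_{j\in S\setminus\{i\}}J_{ij}z_iz_j\,p(S\setminus\{i,j\}).$$
We prove $p(S)\ge\frac12p(S\setminus\{i\})>0$ by induction on $|S|$, starting from $p(\emptyset)=1$. The induction hypothesis gives $0<p(S\setminus\{i,j\})\le2p(S\setminus\{i\})$. So the sum has absolute value at most $\frac12p(S\setminus\{i\})$, as required. ∎

Let $P$ be a probability measure on $\{-1,1\}^V$, and let $M$ be a symmetric matrix with nonnegative entries and zero diagonal. Given a partition $V=A\sqcup B$, call a tetrahedral $\Phi$ *admissible* if $\partial_i\partial_j\Phi\ge0$ on $[-1,1]^V$ for all $i\in A$ and $j\in B$.

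An *$M$-bridge* for this partition is a continuous, piecewise $C^1$ path $(Q_\tau)_{0\le\tau\le1}$ of probability measures, with $Q_0=P_A\otimes P_B$ and $Q_1=P$, such that
$$\frac d{d\tau}Q_\tau\Phi\le\sum_{i\in A,\,j\in B}M_{ij}\,Q_\tau(\partial_i\partial_j\Phi)\qquad\text{for all admissible }\Phi.\tag{2}$$

**Proposition 4.** Let $0<\varepsilon<1$. Suppose that the row sums of $M$ are at most $\varepsilon^2/4$, and that every partition has an $M$-bridge. Let $Y\sim P$, and let $Z$ be an independent vector given by Lemma 3 for $J=M/\varepsilon^2$. Independently for each $i$, put $X_i=Z_i$ with probability $\varepsilon$ and $X_i=Y_i$ otherwise. Then $X$ is NA.

*Proof.* It is enough to consider a partition $V=A\sqcup B$ and nondecreasing functions $f,g$ of the coordinates in $A$ and $B$ respectively. The product $fg$ is tetrahedral.

Let $J^\tau$ be $J$ with the entries between $A$ and $B$ multiplied by $\tau$, and let $G^\tau,Z^\tau$ be the corresponding vectors of Lemma 3. Take $Y^\tau\sim Q_\tau$ independent of them, and set
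$$h(\tau)=\mathbb E(fg)\big((1-\varepsilon)Y^\tau+\varepsilon Z^\tau\big)=\mathbb E(fg)\big((1-\varepsilon)Y^\tau+\varepsilon G^\tau\big).$$
By (1), $h(1)=\mathbb Ef(X)g(X)$ and $h(0)=\mathbb Ef(X)\,\mathbb Eg(X)$.

For each $z\in\{-1,1\}^V$, the function $y\mapsto(fg)((1-\varepsilon)y+\varepsilon z)$ is admissible. Thus (2) bounds the part of $h'$ that comes from the law of $Y^\tau$. We compute the other part by Gaussian interpolation, and then return from $G^\tau$ to $Z^\tau$ by Lemma 3. This gives
$$h'(\tau)\le\sum_{i\in A,\,j\in B}\big((1-\varepsilon)^2M_{ij}-\varepsilon^2J_{ij}\big)\,\mathbb E(\partial_if\,\partial_jg)\big((1-\varepsilon)Y^\tau+\varepsilon Z^\tau\big).$$
Each coefficient is nonpositive and each expectation is nonnegative. Hence $h(1)\le h(0)$. ∎

## 3. A hypergraph

In Sections 3–5, $n$ is sufficiently large,
$$k=32\lceil\log_2n\rceil,\qquad N=\lfloor n/(k+1)\rfloor,$$
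and $\Delta$ is an integer with $k\le\Delta\le N^{2/3}$. All estimates are uniform in $\Delta$. Let $I=[k]\times[N]$ be the set of *inputs*, and let $O$ be a disjoint set of $N$ *outputs*.

**Lemma 5.** One can assign to each $j\in O$ a family $\mathcal E_j$ of $\Delta$ subsets of $I$ of size $k$, called edges, with the following properties. Write $W_j=\bigcup_{e\in\mathcal E_j}e$.

* **(H1)** The edges in each $\mathcal E_j$ are pairwise disjoint.
* **(H2)** Each input lies in at most $2\Delta$ of the sets $W_j$.
* **(H3)** If $e\in\mathcal E_j$ and $j'\ne j$, then $|e\cap W_{j'}|\le8$.
* **(H4)** If $U\subset I$ and $|U|\le kN/2$, then one can choose subsets $S_e\subset e$ of size $k/4$, one for each edge, so that every $a\in U$ lies in at most $k$ of them.

*Proof.* For $j\in O$ and $b\in[k]$, choose independent uniformly random injections $\pi_{j,b}:[\Delta]\to[N]$. Let the $r$th edge of $\mathcal E_j$ be $\{(b,\pi_{j,b}(r)):b\in[k]\}$. Then (H1) holds.

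The number of sets $W_j$ containing a given input is binomial with mean $\Delta$. So (H2) fails with probability at most $kN\exp(-\Delta/3)=o(1)$. Property (H3) fails with probability at most
$$N^2\Delta\,(k\Delta/N)^9\le k^9N^{-1/3}=o(1).$$

Call an edge *heavy for $U$* if at least $3k/4$ of its points lie in $U$. We claim that, with probability $1-o(1)$, every $U$ with $|U|\le kN/2$ has at most $|U|$ heavy edges.

Fix $U$ with $|U|=\ell\ge1$ and $\alpha=\ell/(kN)\le1/2$. Condition on any collection of edges other than $e$. The $k$ points of $e$ are then independent, and each is uniform on a set of at least $N-\Delta$ points of its layer $\{b\}\times[N]$. Hence the conditional mean of $|e\cap U|$ is at most $1.1\alpha k$. Apply Markov's inequality to $\alpha^{-|e\cap U|}$, followed by the AM–GM inequality. The conditional probability that $e$ is heavy is at most
$$\big(\alpha^{3/4}(2.1-1.1\alpha)\big)^k\le\alpha^{k/10}.$$
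The last step holds because $\alpha^{0.65}(2.1-1.1\alpha)$ is increasing on $(0,1/2]$ and is less than 1 at $\alpha=1/2$.

There are at most $(3/\alpha)^\ell$ choices of $U$, and at most $(3\Delta/\alpha)^\ell$ choices of $\ell$ edges. The claim therefore fails with probability at most
$$\sum_{\ell\ge1}\big(36\Delta\,2^{-k/10}\big)^\ell=o(1).$$

It remains to deduce (H4) from the claim. By counting incidences, every nonempty $U'\subset U$ contains a point that lies in at most $k$ of the edges heavy for $U'$. Order $I$ by listing first the points outside $U$, and then repeatedly removing such a point from what remains of $U$. Let $S_e$ consist of the first $k/4$ points of $e$ in this order.

If $a\in S_e\cap U$, then the last $3k/4$ points of $e$ are still present when $a$ is removed. So $e$ is heavy for the remaining set at that moment. By the choice of $a$, there are at most $k$ such edges. ∎

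## 4. The negatively associated measure

Fix a hypergraph as in Lemma 5. Put $V=I\sqcup O$ and
$$\theta=\Delta^{-1/2},\qquad\delta=\frac1{128k^3},\qquad\lambda=\delta\theta,\qquad R=\max\Big\{40,\ \Big(\frac{N\theta^3}{k^2}\Big)^{1/2}\Big\}.$$
Note that $\lambda\theta\Delta=\delta$.

Attach a sign $\sigma_e\in\{-1,1\}$ to each edge. The signs are arbitrary in this section and will be chosen in Section 5. For $x\in\{-1,1\}^I$ define
$$\chi_e(x)=\sigma_e\prod_{a\in e}x_a,\qquad u_j(x)=\sin\Big(\theta\sum_{e\in\mathcal E_j}\chi_e(x)\Big).$$
By (H1), flipping $x_a$ changes $u_j$ by at most $2\theta\,\mathbf 1_{\{a\in W_j\}}$.

For $|s|\le\lambda$, let $P^s$ be the law of $(x,y)\in\{-1,1\}^I\times\{-1,1\}^O$, where $x$ is uniform and, given $x$, the $y_j$ are independent with means $su_j(x)$. By (1),
$$P^s\Phi=\mathbb E_x\Phi(m_s(x)),\qquad\text{where } m_s(x)=\big(x,(su_j(x))_{j\in O}\big).\tag{3}$$
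Finally, let $\gamma$ be a standard Gaussian variable and set
$$s(\gamma)=\lambda\tanh(\gamma/R),\qquad P=\mathbb E\,P^{s(\gamma)}.$$

### 4.1 Half of the inputs barely see the parameter

**Lemma 6.** Let $h$ depend only on the coordinates in $B\subset V$, and let $|s|\le\lambda$. Then
$$|\partial_sP^sh|\le\sum_{j\in B\cap O}P^s|\partial_jh|.\tag{4}$$
If $|B\cap I|\le kN/2$, then also
$$|\partial_sP^sh|\le8k\theta\sum_{i\in B}P^s|\partial_ih|.\tag{5}$$

*Proof.* Differentiating (3) gives
$$\partial_sP^sh=\sum_{j\in B\cap O}P^s(u_j\,\partial_jh),\tag{6}$$
which proves (4).

For (5), take the sets $S_e$ given by (H4) for $U=B\cap I$. Fix $j\in B\cap O$, and list the parities of $\mathcal E_j$ as $\chi_1,\dots,\chi_\Delta$. Telescoping the quantities $(\cos\theta)^{\Delta-r}\sin(\theta\sum_{q\le r}\chi_q)$ gives
$$u_j=\sum_{r=1}^\Delta\chi_r\,\sin\theta\,(\cos\theta)^{\Delta-r}\cos\Big(\theta\sum_{q<r}\chi_q\Big).$$
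Thus $u_j=\sum_{e\in\mathcal E_j}\chi_ev_e$, where $|v_e|\le\theta$. By (H1), $v_e$ does not depend on the coordinates in $e$.

Fix $e\in\mathcal E_j$, and write $S=S_e$, $x^S=\prod_{a\in S}x_a$ and $\phi=\partial_jh$. None of $\chi_e,v_e,\phi$ depends on $y_j$. Integrate out $y_j$, and condition on all the remaining coordinates except $x_S$. Then $v_e$ is constant and $\chi_e=\pm x^S$. The conditional law $\nu$ of $x_S$ has density $\exp H$ with respect to the uniform measure, where
$$H=\text{const}+\sum_{j'\ne j}\log\big(1+sy_{j'}u_{j'}(x)\big).$$

By (H3), $H$ is a polynomial of degree at most 8 in $x_S$. By (H2), flipping one variable changes $H$ by at most $2\Delta\cdot4\lambda\theta=8\delta$. So the oscillation of $H$ is at most $2k\delta\le\log2$. Since $\exp H$ is a probability density, it follows that $|H|\le\log2$.

Let $\mathbb E_S$ denote the uniform average over $x_S$. We have $\mathbb E_S(x^SH^p)=0$ whenever $8p<|S|=k/4$. Consequently
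$$|\mathbb E_S(x^S\exp H)|\le\sum_{p\ge k/32}\frac1{p!}\le\frac1n\le\frac1\Delta.$$
Averaging one coordinate at a time gives $\mathbb E_S|\phi-\mathbb E_S\phi|\le\sum_{a\in S}\mathbb E_S|\partial_a\phi|$. Since $\frac12\le\exp H\le2$, we obtain
$$|\nu(x^S\phi)|\le\frac{|\mathbb E_S\phi|}\Delta+2\,\mathbb E_S|\phi-\mathbb E_S\phi|\le\frac2\Delta\,\nu|\phi|+4\sum_{a\in S}\nu|\partial_a\phi|.$$
Removing the conditioning,
$$|P^s(\chi_ev_e\,\partial_jh)|\le\frac{2\theta}\Delta\,P^s|\partial_jh|+4\theta\sum_{a\in S_e\cap B}P^s|\partial_a\partial_jh|.$$

Given all other coordinates, $y_j$ takes each value with probability at least $1/4$. Hence $P^s|\partial_j\partial_ah|\le2P^s|\partial_ah|$. Now sum over $e\in\mathcal E_j$ and $j\in B\cap O$. By (H4), each $a\in B\cap I$ occurs at most $k$ times. So (6) yields
$$|\partial_sP^sh|\le2\theta\sum_{j\in B\cap O}P^s|\partial_jh|+8k\theta\sum_{a\in B\cap I}P^s|\partial_ah|,$$
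which proves (5). ∎

### 4.2 The bridges

For $i\in V$ and $a\in I$, put
$$L_{ia}=\mathbf 1_{\{i=a\}}\quad(i\in I),\qquad L_{ia}=\lambda\theta\,\mathbf 1_{\{a\in W_i\}}\quad(i\in O).$$
Define symmetric matrices with zero diagonal by setting, for $i\neq j$,
$$M^{(1)}_{ij}=\frac{8k\theta\lambda^2}{R^2}\,\mathbf 1_{\{i\in O\text{ or }j\in O\}},\qquad M^{(2)}_{ij}=4\sum_{a\in I}L_{ia}L_{ja}.$$
Let $M=2(M^{(1)}+M^{(2)})$. This matrix vanishes on $I\times I$ and does not depend on the signs $\sigma_e$.

**Lemma 7.** The row sums of $M$ are at most $1/(4k^2)$, and every partition of $V$ has an $M$-bridge for $P$.

*Proof.* **Row sums.** We have $|V|\le2kN$ and $N\theta^3\le k^2R^2$. So the row sums of $M^{(1)}$ are at most $16k^4\delta^2\le1/(16k^2)$.

By (H2), $\sum_{j\in O}L_{ja}\le2\delta$ for every input $a$. Also $\sum_aL_{ja}=k\delta$ for every output $j$. Hence an input row of $M^{(2)}$ has sum at most $8\delta$, and an output row has sum at most $4k\delta(1+2\delta)$. Both are at most $8k\delta=1/(16k^2)$. This proves the first assertion.

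Now fix a partition $V=A\sqcup B$, labelled so that $|B\cap I|\le kN/2$. We construct two consecutive paths satisfying (2), with $M^{(1)}$ and $M^{(2)}$ respectively. Running each at double speed gives an $M$-bridge.

**First path: coupling the parameters.** Let $\gamma_1,\gamma_2$ be standard Gaussians with correlation $\tau$, and set
$$Q_\tau=\mathbb E\big[P_A^{s(\gamma_1)}\otimes P_B^{s(\gamma_2)}\big].$$
Then $Q_0=P_A\otimes P_B$. Let $\Phi$ be admissible. Applying (4) on $A$ and then (5) on $B$ gives
$$\big|\partial_s\partial_r(P_A^s\otimes P_B^r)\Phi\big|\le8k\theta\sum_{i\in A\cap O,\ j\in B}(P_A^s\otimes P_B^r)(\partial_i\partial_j\Phi).$$
Since $|s'(\gamma)|\le\lambda/R$, Gaussian interpolation yields (2) with $M^{(1)}$.

**Second path: coupling the inputs.** Let $(x_a,x'_a)$, $a\in I$, be independent pairs with law $(1+\tau x_ax'_a)/4$, independent of $\gamma$. Let $w\in[-1,1]^V$ agree with $m_{s(\gamma)}(x)$ on $A$ and with $m_{s(\gamma)}(x')$ on $B$. Define $Q_\tau\Phi=\mathbb E\Phi(w)$ for tetrahedral $\Phi$. By (1), $Q_\tau$ is a probability measure. This path starts at the endpoint of the first path and ends at $P$.

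Fix $a\in I$, and condition on $\gamma$ and on all pairs other than $(x_a,x'_a)$. Regard $w$ as a function of $(\alpha,\beta)=(x_a,x'_a)$. Its $A$-coordinates are affine in $\alpha$ and its $B$-coordinates are affine in $\beta$, with slopes $d_i$ satisfying $|d_i|\le L_{ia}$. Extend $w$ affinely to $[-1,1]^2$.

The derivative $\frac d{d\tau}Q_\tau\Phi$ is the sum over $a$ of the expectations of
$$\frac14\sum_{\alpha,\beta=\pm1}\alpha\beta\,\Phi(w(\alpha,\beta))=\frac14\int_{[-1,1]^2}\sum_{i\in A,\,j\in B}d_id_j\,\partial_i\partial_j\Phi(w(\alpha,\beta))\,d\alpha\,d\beta.\tag{7}$$

We claim that every tetrahedral $\phi$ that is nonnegative on the cube satisfies
$$\phi(w(\alpha,\beta))\le4\,\mathbb E_{x_a,x'_a}\,\phi(w(x_a,x'_a))\qquad\text{for all }(\alpha,\beta)\in[-1,1]^2.\tag{8}$$
By (1), it suffices to compare the underlying measures on the discrete cube point by point.

* The inputs other than $a$ have the same fixed values on both sides.
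* On the right, input $a$ takes each value with probability $1/2$. This costs a factor of at most 2.
* The output means lie in $[-\frac12,\frac12]$. At any two values of $(\alpha,\beta)$ they differ in $\ell_1$ norm by at most $2\sum_{j\in O}L_{ja}\le4\delta$. So the corresponding product measures on the outputs have likelihood ratio at most $\exp(8\delta)\le2$.

This proves (8). Inserting (8) into (7) with $\phi=\partial_i\partial_j\Phi$, taking expectations and summing over $a$ gives (2) with $M^{(2)}$. ∎

Apply Proposition 4 with $\varepsilon=1/k$ and $Y\sim P$, where $Y\sim P^{s(\gamma)}$ given $\gamma$. The resulting vector $X\in\{-1,1\}^V$ is NA for every choice of the signs. Both $Y$ and $Z$ are centered, so $\mathbb EX=0$.

Appending $n-|V|$ independent fair signs preserves NA and the mean. It remains to find the function $f$ on $\{-1,1\}^V$.

## 5. Proof of Theorem 1

Let $d_H$ be the Hamming distance, and define
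$$T(x,y)=\sum_{j\in O}y_ju_j(x),\qquad F(x,y)=\max_{x'\in\{-1,1\}^I}\big\{T(x',y)-k\,d_H(x,x')\big\}.$$
Then $F\ge T$. Flipping an input changes $F$ by at most $k$, and flipping an output changes it by at most 2. Thus $f=F/k$ is 1-Lipschitz.

Write $\mathbb E_s$ for the expectation of a function of $X$ when the parameter is fixed at $s$. That is, $Y\sim P^s$, while $Z$ and the replacement rule are unchanged.

**Step 1: the signs can be chosen so that $\mathbb E_0(F-T)\le1$.**

Take the $\sigma_e$ independent and uniform. Fix $x,y,x'$ and put $D_j=y_j(u_j(x')-u_j(x))$. As functions of the signs, the $D_j$ are independent and symmetric, and $|D_j|\le2$. Moreover,
$$|D_j|\le2\theta\,\Big|\sum_{e\in\mathcal E_j:\ \chi_e(x')\ne\chi_e(x)}\chi_e(x)\Big|.$$
The set of edges whose parity changes does not depend on the signs. By (H1) and (H2), it has at most $2\Delta\,d_H(x,x')$ members. Therefore
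$$\sum_j\mathbb E_\sigma D_j^2\le8\,d_H(x,x').$$
Since $\cosh z\le1+z^2$ for $|z|\le2$,
$$\mathbb E_\sigma\exp\big(T(x',y)-T(x,y)\big)=\prod_j\mathbb E_\sigma\cosh D_j\le\exp\big(8\,d_H(x,x')\big).$$
Bounding the maximum over $x'$ by a sum, we get
$$\mathbb E_\sigma\exp\big(F(x,y)-T(x,y)\big)\le\big(1+\exp(8-k)\big)^{kN}\le\exp(1).$$
By Jensen's inequality, $\mathbb E_\sigma(F-T)(x,y)\le1$ for every $(x,y)$.

At $s=0$ the law of $X$ does not depend on the signs, because $P^0$ is uniform and $M$ does not depend on them. By Fubini's theorem, some choice of signs satisfies $\mathbb E_0(F-T)\le1$. Fix this choice.

**Step 2: $\mathbb E_sT-\mathbb E_0T\ge sN/8$ for $0\le s\le\lambda$.**

Write $Y=(x,y)$. For each output $j$,
$$\mathbb E_s[X_ju_j(X_I)]=\varepsilon\,\mathbb E[Z_ju_j(X_I)]+(1-\varepsilon)\,s\,\mathbb E[u_j(x)u_j(X_I)].$$
Neither expectation on the right depends on $s$.

Because $M$ vanishes on $I\times I$, Lemma 3 shows that $Z_I$ is uniform. So the pairs $(x_a,X_a)$, $a\in I$, are independent pairs of fair signs with correlation $1-\varepsilon$. For $e\in\mathcal E_j$, the Fourier–Walsh coefficient of $u_j$ at $e$ is $\widehat u_j(e)=\sigma_e\sin\theta\,(\cos\theta)^{\Delta-1}$. Hence
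$$(1-\varepsilon)\,\mathbb E[u_j(x)u_j(X_I)]=\sum_{S\subset I}(1-\varepsilon)^{|S|+1}\,\widehat u_j(S)^2\ge\Big(1-\frac1k\Big)^{k+1}\Delta\sin^2\theta\,(\cos\theta)^{2\Delta-2}.$$
As $n\to\infty$, the right side tends to $\exp(-2)>1/8$. Summing over $j$ completes the step.

**Step 3: the conditional mean of $f$.**

Steps 1 and 2, together with $F\ge T$, give
$$\mathbb E_sF-\mathbb E_0F\ge sN/8-1\qquad(0\le s\le\lambda).$$

We also need an upper bound on the overall mean. The laws of $X$ at parameters $s$ and $0$ can be coupled so that the inputs agree and each output differs with probability at most $|s|/2$. So $|\mathbb E_sF-\mathbb E_0F|\le|s|N$, and
$$\mathbb EF(X)-\mathbb E_0F\le N\,\mathbb E|s(\gamma)|\le\lambda N/R\le\lambda N/40.$$

On the event $\{\gamma\ge R\}$ we have $s(\gamma)\ge\lambda\tanh1\ge3\lambda/4$. Note that $\frac3{32}-\frac1{40}>\frac1{16}$ and that $\lambda N\to\infty$. For large $n$ we conclude that
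$$\mathbb E[f(X)\mid\gamma]-\mathbb Ef(X)\ge2t_\Delta\quad\text{on }\{\gamma\ge R\},\tag{9}$$
where
$$t_\Delta=\frac{\lambda N}{32k}=\frac N{4096\,k^4\sqrt\Delta}.$$

**Step 4: choice of $\Delta$.** Recall that $k\asymp\log n$ and $N\asymp n/k$.

For (a), take $\Delta=\lceil(N/k^2)^{2/3}\rceil$. Then $k\le\Delta\le N^{2/3}$ and $R=40$. By (9),
$$\operatorname{Var}f(X)\ge4t_\Delta^2\,\mathbb P(\gamma\ge40)\ge c'N^{4/3}k^{-20/3}\ge c\,\frac{n^{4/3}}{\log^8n}.$$

For (b), take $\Delta=\lfloor(N/(4096\,k^4t))^2\rfloor$. In the stated range of $t$ we have $\Delta\asymp n^2/(k^{10}t^2)$, so $k\le\Delta\le N^{2/3}$ for large $n$. Also $t_\Delta\ge t$, and
$$R^2\le1600+\frac N{k^2\Delta^{3/2}}\le C'\,\frac{k^{12}t^3}{n^2}.$$
We always have $f(X)-\mathbb Ef(X)\le n$. Thus (9) implies
$$\mathbb P\big(f(X)-\mathbb Ef(X)\ge t\mid\gamma\big)\ge t/n\qquad\text{on }\{\gamma\ge R\}.$$
Therefore
$$\mathbb P\big(f(X)-\mathbb Ef(X)\ge t\big)\ge\frac1n\,\mathbb P(\gamma\ge R)\ge\exp(-R^2-\log n).$$
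Since $t^3\ge n^2$, the term $\log n$ is absorbed into $Ct^3\log^{12}n/n^2$. ∎

## 6. Proof of Theorem 2

Here we evaluate the tetrahedral extension outside the unit cube.

**Proposition 8.** Let $X\in\{-1,1\}^n$ be NA. Let $\Psi$ be tetrahedral with $|\partial_i\Psi|\le b_i$ on $[-2,2]^n$, and put $v=\sum_ib_i^2$. Then, for all $\zeta\in\mathbb R$,
$$\mathbb E\exp\big(\zeta(\Psi(X)-\mathbb E\Psi(X))\big)\le\exp(4v\zeta^2).$$

*Proof.* First let $g$ be tetrahedral with $0\le\partial_ig\le2b_i$ on $[-2,2]^n$ and $\mathbb Eg(X)=0$. Put $\psi(\zeta)=\log\mathbb E\exp(\zeta g(X))$. Let $\eta$ be an independent uniform sign vector, and set
$$g_\pm(x)=g\big((1\pm\eta_1)x_1,\dots,(1\pm\eta_n)x_n\big).$$
Since $g$ is tetrahedral, $\mathbb E_\eta g_\pm(x)=g(x)$.

For fixed $\eta$, the functions $g_+$ and $g_-$ are nondecreasing and depend on disjoint sets of coordinates. So $\exp(\zeta g_+)$ and $\exp(\zeta g_-)$ are monotone in the same direction, and NA applies to them. Let $X'$ be an independent copy of $X$. Jensen's inequality and NA give
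$$\mathbb E\exp(2\zeta g(X))\le\mathbb E\exp\big(\zeta g_+(X)+\zeta g_-(X)\big)\le\mathbb E\exp\big(\zeta g_+(X)+\zeta g_-(X')\big).$$

Flipping $\eta_i$ changes $g_+(X)+g_-(X')$ by at most $8b_i$. The bounded differences inequality in $\eta$, applied for fixed $X$ and $X'$, yields
$$\psi(2\zeta)\le2\psi(\zeta)+8v\zeta^2.$$
Iterating gives $\psi(\zeta)\le2^m\psi(2^{-m}\zeta)+4v\zeta^2$ for every $m$. Since $\psi(0)=\psi'(0)=0$, letting $m\to\infty$ gives $\psi(\zeta)\le4v\zeta^2$.

Finally, $\Psi=\frac12(g_1-g_2)$, where $g_1=\sum_ib_ix_i+\Psi$ and $g_2=\sum_ib_ix_i-\Psi$. After centering, both functions are of the type just treated. The Cauchy–Schwarz inequality completes the proof. ∎

*Proof of Theorem 2.* (a) We may assume $d\ge1$. For $x\in[-1,1]^n$, the polynomial $r\mapsto\partial_if(rx)$ has degree at most $d-1$ and is bounded by $1/2$ on $[-1,1]$. By the extremal property of Chebyshev polynomials, its absolute value at $r=2$ is at most $\frac12\cdot4^{d-1}$. Apply Proposition 8 with $v=16^{d-1}n/4$. Chernoff's method bounds the tail by
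$$\exp\big(-t^2/(16v)\big)\le\exp\big(-t^2/(16^dn)\big).$$

(b) By (1), $\mathbb E[f(\widetilde X)\mid X]=\Psi(X)$, where $\Psi(x)=f(x/2)$. On $[-2,2]^n$ we have $|\partial_i\Psi|\le1/4$. Given $X$, the coordinates of $\widetilde X$ are independent. Combining the conditional bounded differences inequality with Proposition 8 gives
$$\mathbb E\exp\big(\zeta(f(\widetilde X)-\mathbb Ef(\widetilde X))\big)\le\exp\Big(\frac{n\zeta^2}8+\frac{n\zeta^2}4\Big).$$
Markov's inequality with $\zeta=4t/(3n)$ finishes the proof. ∎

## References

1. R. Adamczak, M. Kotowski, B. Polaczyk, M. Strzelecki, *A note on concentration for polynomials in the Ising model*, Electron. J. Probab. 24 (2019).
2. R. Adamczak, B. Polaczyk, *Concentration inequalities for some negatively dependent binary random variables*, arXiv:2108.12636.
3. D. Dubhashi, D. Ranjan, *Balls and bins: a study in negative dependence*, Random Structures Algorithms 13 (1998), 99–124.
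4. S. Duppala, G. Z. Li, J. Luque, A. Srinivasan, R. Valieva, *Concentration of submodular functions and read-$k$ families under negative dependence*, arXiv:2309.05554.
5. R. Eldan, O. Shamir, *Log concavity and concentration of Lipschitz functions on the Boolean hypercube*, arXiv:2007.13108.
6. K. Garbe, J. Vondrák, *Concentration of Lipschitz functions of negatively dependent variables*, arXiv:1804.10084.
7. O. J. Heilmann, E. H. Lieb, *Theory of monomer-dimer systems*, Comm. Math. Phys. 25 (1972), 190–232.
8. K. Joag-Dev, F. Proschan, *Negative association of random variables, with applications*, Ann. Statist. 11 (1983), 286–295.
9. C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics 1989, Cambridge Univ. Press, 148–188.
10. A. Panconesi, A. Srinivasan, *Randomized distributed edge coloring via an extension of the Chernoff–Hoeffding bounds*, SIAM J. Comput. 26 (1997), 350–368.
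11. R. Pemantle, Y. Peres, *Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures*, Combin. Probab. Comput. 23 (2014), 140–160; arXiv:1108.0687.
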